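\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\nb}{\overline n}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\title{The $\GL(2)$ large sieve and the Rankin--Selberg conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

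\begin{abstract}
We prove that every finite set $\cF$ of cuspidal automorphic representations of $\GL_2/\Q$ with a common central character satisfies a large sieve inequality with constant essentially $D+X$. Here $X$ is the length of the sum and $D^2$ is the largest Rankin--Selberg conductor of a pair from $\cF$. For families with specified local components, $D$ is essentially the Plancherel volume. We thus extend the optimal large sieve inequality of Hu, Petrow and Young to all local components and central characters, with no hypotheses on a test function. We also show that one of their hypotheses is redundant and that another cannot be dropped: there are harmonic families on $\PGL_2$ whose large sieve constant is $(|\cF|+X)^{6/5+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The spectral large sieve of Deshouillers and Iwaniec \cite{DI} measures how close the Hecke eigenvalues of cusp forms are to being orthogonal. In Jutila's version \cite{Ju} it says that, for Hecke--Maass cusp forms $u$ on $\SL_2(\Z)$ and $1\le\Delta\le T$,
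\begin{equation}\label{jutila}
\sum_{T\le t_u\le T+\Delta}\Big|\sum_{n\le X}a_n\lambda_u(n)\Big|^2\ll_\eps (TX)^\eps(T\Delta+X)\|\mathbf a\|^2 .
\end{equation}
The family in \eqref{jutila} is defined by a condition on the archimedean component. Hu, Petrow and Young \cite[Thm.\ 1.8]{HPY} gave a Petersson/Bruggeman--Kuznetsov formula for families $\cF$ on $\PGL_2/\Q$ that are defined by conditions at finite places. From it they deduced a large sieve inequality with the optimal constant $|\cF|+X$, up to $\eps$-powers, provided that a test function for $\cF$ satisfies four hypotheses \cite[Thm.\ 1.23]{HPY}. Di Scipio \cite{DS1,DS2} has since extended their formula in several directions.

For a set $\cF$ that carries no trace formula, the known bounds come from duality and Rankin--Selberg theory, following Duke and Kowalski \cite{DK}. If all the Rankin--Selberg conductors are at most $D^2$, then Pascadi and Thorner \cite[Thm.\ 1.1]{PT} obtain the constant $D|\cF|+X$, in any rank and over any number field. For the family in \eqref{jutila} one has $D\asymp T\Delta$, so the first term is the square of what it should be.

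In this paper we remove the factor $|\cF|$ for $\GL_2/\Q$, and we examine which of the hypotheses of \cite{HPY} are needed. The new features are:
\begin{itemize}
\item the constant $D+X$ for an arbitrary set of cusp forms with a common central character (Theorem \ref{main});
\item a version for specified local components in which the $\eps$-power is reduced to a double logarithm, or to a constant in the depth aspect (Theorem \ref{sharp});
\item a local theorem behind both of these, which treats all representations of $\GL_2(\Q_p)$, including the non-dihedral ones for $p=2$ (Theorem \ref{local});
\item the removal of one hypothesis from \cite[Thm.\ 1.23]{HPY}, and a counterexample to the optimal large sieve for general harmonic families (Theorems \ref{noFTB} and \ref{counter}).
\end{itemize}

\subsection{Statement of results}
A \emph{cusp form} $\pi$ will mean a unitary cuspidal automorphic representation of $\GL_2/\Q$ whose central character has finite order. We write $q(\pi)$ for its conductor, $\lambda_\pi(n)$ for the coefficients of $L(s,\pi)$, and $\frac14+t_\pi^2$ for its Casimir eigenvalue. Thus $t_\pi=i(\kappa-1)/2$ for a holomorphic form of weight $\kappa$. The analytic conductor of $\pi$ is $q(\pi)(1+|t_\pi|)^2$.

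\begin{definition}[Rankin--Selberg diameter]
For cusp forms $\pi,\pi'$, let $q(\pi\times\tilde\pi')$ be the conductor of $L(s,\pi\times\tilde\pi')$ and put
\[
d_\infty(\pi,\pi')=(1+|t_\pi+t_{\pi'}|)(1+|t_\pi-t_{\pi'}|).
\]
For a finite set $\cF$ of cusp forms, put
\[
D(\cF)=\max_{\pi,\pi'\in\cF}\ q(\pi\times\tilde\pi')^{1/2}\,d_\infty(\pi,\pi').
\]
\end{definition}
Up to a bounded factor, $D(\cF)^2$ is the largest analytic conductor among the $L(s,\pi\times\tilde\pi')$.

\begin{theorem}\label{main}
Let $\cF$ be any set of cusp forms with a common central character and analytic conductors at most $Q$. For all $X\ge1$ and all complex numbers $a_n$,
\begin{equation}\label{eq:main}
\sum_{\pi\in\cF}\Big|\sum_{n\le X}a_n\lambda_\pi(n)\Big|^2\ll_\eps (QX)^\eps\big(D(\cF)+X\big)\|\mathbf a\|^2 .
\end{equation}
\end{theorem}

When the Rankin--Selberg conductors divide a common integer we can be more precise. Let $\nu(M)=M\prod_{p\mid M}(1+p^{-1})$, and write
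\[
\mathcal S(\cF,\mathbf a)=\sum_{\pi\in\cF}\frac1{L(1,\Ad\pi)}\Big|\sum_{n\le X}a_n\lambda_\pi(n)\Big|^2 .
\]

\begin{theorem}\label{sharp}
Let $\cF$ be a finite set of cusp forms with a common central character. Let $M$ be a positive integer, and suppose that $q(\pi\times\tilde\pi')\mid M^2$ and $d_\infty(\pi,\pi')\le Y$ for all $\pi,\pi'\in\cF$. Then, with an absolute implied constant,
\[
\mathcal S(\cF,\mathbf a)\ll\frac{\nu(M)}{M}\,(MY+X)\|\mathbf a\|^2 .
\]
\end{theorem}
Note that $\nu(M)/M\ll\log\log 3M$, and that $\nu(M)/M\le 3/2$ if $M$ is a prime power.

\begin{example}
Let $S$ be a finite set of primes, and for each $p\in S$ choose any supercuspidal representation $\sigma_p$ of $\GL_2(\Q_p)$. Let $c_p$ be the least conductor exponent of a twist of $\sigma_p$, and put $M=\prod_{p\in S}p^{\lceil c_p/2\rceil}$. The conductor exponent of $\sigma_p\times\tilde\sigma_p$ is $2\lceil c_p/2\rceil$ (see \cite[\S2.3]{BH}), and $p^{\lceil c_p/2\rceil}$ is the formal degree of $\sigma_p$ up to a bounded factor.

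Let $\cF$ consist of the cusp forms of a given central character such that $\pi_p\simeq\sigma_p$ for $p\in S$, the prime-to-$S$ part of $q(\pi)$ is at most $R$, and $T\le t_\pi\le T+\Delta$, where $1\le\Delta\le T$. Then $D(\cF)\ll MR^2T\Delta$, which is essentially the Plancherel volume of the family, and \eqref{eq:main} holds with constant $MR^2T\Delta+X$. If $R=1$, then Theorem \ref{sharp} applies with $Y\asymp T\Delta$. The same holds for holomorphic forms with weights in $[T,T+\Delta]$. The case $R=1$ with trivial central character is in \cite{HPY}, with an $\eps$-loss and with $\sigma_2$ of large conductor if $2\in S$.
\end{example}

\begin{remark}
Taking $X=1$ in \eqref{eq:main} gives $|\cF|\ll Q^\eps D(\cF)$. This shows that the condition on central characters is needed: the newforms of weight $12$, prime level $p$ and arbitrary non-trivial nebentypus have $|\cF|\asymp p^2$ and $D(\cF)\asymp p^{3/2}$. That family was studied by Iwaniec and Li \cite{IL}.
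\end{remark}

Both theorems rest on the fact that a family with Rankin--Selberg conductors dividing $M^2$ behaves like a family of level $M$. The precise statement is local, and uses the notation of Section \ref{notation}.

\begin{theorem}\label{local}
Let $\sigma_0$ be a local representation of $\GL_2(\Q_p)$ and let $k\ge0$. There is a function $\Theta$ on $K_0(p^k)$, of mean square $1$, with the following property. Every local representation $\sigma$ with the same central character as $\sigma_0$ and with $c(\sigma\times\tilde\sigma_0)\le2k$ has a Whittaker function $W$ such that
\[
W|_{K_0(p^k)}=\Theta\qquad\text{and}\qquad\|W\|^2\le L(1,\sigma\times\tilde\sigma)/\zeta_p(2).
\]
\end{theorem}

The proof uses the local Rankin--Selberg functional equation, and no explicit construction of supercuspidals. A related link between $\gamma(s,\sigma\times\tilde\sigma_0)$ and the Kirillov models of the two factors is W.~Li's $p$-adic Barnes lemma \cite{LiW}.

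To pass from Theorem \ref{local} to the large sieve we use no trace formula. We apply to a linear combination of cusp forms the classical argument that bounds the mean square of the Fourier coefficients of one form by counting lattice points \cite[Thm.\ 3.2]{Iw}. The archimedean step is in the spirit of the analytic newvectors of Jana and Nelson \cite{JN}. When the ramified primes vary, the lattice point count is replaced by Young's large sieve for rationals \cite{You}.

\subsection{The hypotheses of Hu, Petrow and Young}
Let $f=\bigotimes_pf_p$ be a test function on $\PGL_2$ of the finite adeles that satisfies the geometric and spectral assumptions of \cite{HPY}. This is their Hypothesis TF. It means that each $f_p$ is bi-invariant under $a(\Z_p^\times)$, is supported on $Za(y)^{-1}\GL_2(\Z_p)a(y)$ for some $y$, and is of one of two kinds. Either $f_p=\nu(p^c)1_{ZK_0(p^c)}$, or $f_p$ is a \emph{newform projector}, acting on each local representation as $0$ or as the projection onto the newvector.

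Let $N$ be the level of $f$. Let $k(f)=\prod_pp^{k_p}$ be its \emph{geometric conductor}, where $p^{k_p}$ is the least modulus for which the local Kloosterman sums of $f_p$ do not all vanish. The other three hypotheses are as follows.
\begin{itemize}
\item NmL: the family cut out by $f$ is not much larger than $\cF$.
\item FTB: the Mellin transforms of the Kloosterman sums are essentially bounded by $f(1)$.
\item CvF: $k(f)\gg f(1)^{1-\eps}$.
\end{itemize}

\begin{theorem}\label{noFTB}
Suppose that $f$ satisfies TF. Let $\cF$ be a finite set of cusp forms with trivial central character such that $\pi(f)\ne0$ and $d_\infty(\pi,\pi')\le Y$ for all $\pi,\pi'\in\cF$. If $a_n=0$ whenever $(n,N)>1$, then
\[
\mathcal S(\cF,\mathbf a)\ll16^{\#\{p\,\mid\, N\}}f(1)\Big(Y+\frac X{k(f)}\Big)\|\mathbf a\|^2 .
\]
\end{theorem}

This implies \cite[Thm.\ 1.23]{HPY} without FTB. Indeed, in that theorem the forms have a common conductor $q$ with $N\mid q^\infty$, and $Y$ may be taken to be of the size of the archimedean Plancherel volume. The reduction to $(n,q)=1$ and the bound $f(1)Y\ll|\cF|(qT)^\eps$ in \cite[\S5.4]{HPY} make no use of FTB.

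One would most like to remove CvF as well, and so obtain the constant $|\cF|+X$ for every family to which the formula of \cite{HPY} applies. This statement is false.

\begin{theorem}\label{counter}
For each large prime $p$ there is a set $\Omega$ of inertial classes of principal series of $\PGL_2(\Q_p)$, all of conductor $p^6$, with the following property. Let $\cF$ consist of all newforms of weight $12$, level $p^6$ and trivial character with $\pi_p\in\Omega$, and let $X=2p^5\log p$. Then
\[
|\cF|\asymp p^5,\qquad\text{but}\qquad\max_{\|\mathbf a\|=1}\mathcal S(\cF,\mathbf a)\asymp p^6 .
\]
The family $\cF$ is cut out by a test function satisfying TF, NmL and FTB.
\end{theorem}

Here $L(1,\Ad\pi)=p^{o(1)}$ by \cite{HL,LiX}. So CvF cannot be omitted from \cite[Thm.\ 1.23]{HPY}, in its holomorphic form \cite[Rem.\ 1.24]{HPY}. The example also shows that \eqref{eq:main} can be sharp when $|\cF|+X$ is smaller than $D(\cF)$ by a power. We do not determine the large sieve constant of a general union of inertial classes.

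Our construction resembles Bourgain's counterexample to the $\ell^2$ form of Montgomery's large values conjecture \cite{Bo}. For other failures of the optimal large sieve see \cite{IL,DR,dFDH}.

\subsection{Notation, conventions, and measure normalizations}\label{notation}
Let $G=\GL_2$, with center $Z$ and upper unipotent subgroup $\mathbf N$, and put
\[
n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\quad \nb(x)=\begin{pmatrix}1&\\x&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\quad w=\begin{pmatrix}&-1\\1&\end{pmatrix}.
\]
The group $K_0(p^k)\subseteq G(\Z_p)$ consists of the matrices with lower left entry in $p^k\Z_p$. Compact groups and finite sets carry probability measures, unless we say otherwise. The measures $dx$ and $d^\times y$ on $\Q_p$ and $\Q_p^\times$ give volume $1$ to $\Z_p$ and $\Z_p^\times$. Whittaker models are taken with respect to the character $\psi$ of $\mathbb A/\Q$ with $\psi_\infty(x)=e(x)$.

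A \emph{local representation} $\sigma$ is an irreducible, unitary, generic representation of $G(\Q_v)$. For $v=p$ we write $c(\cdot)$ for conductor exponents. The inner product
\[
\langle W,W'\rangle=\int_{\Q_v^\times}W(a(y))\overline{W'(a(y))}\,d^\times y
\]
on the Whittaker model is invariant, and every function in $C_c^\infty(\Q_v^\times)$ has the form $W(a(y))$ for a unique smooth vector $W$ (see \cite[\S3]{JS} for $v=\infty$).

Put $\ell(\sigma)=L(1,\sigma\times\tilde\sigma)/\zeta_p(2)$, which is unchanged by unitary twists. The newvector $W^{\rm new}$ with $W^{\rm new}(1)=1$ satisfies
\begin{equation}\label{newnorm}
1\le\|W^{\rm new}\|^2\le\ell(\sigma).
\end{equation}
Indeed, $\|W^{\rm new}\|^2=\ell(\sigma)$ if $\sigma$ is unramified. The two quantities are $\zeta_p(2)$ and $\zeta_p(1)$ for an unramified twist of Steinberg, and $\zeta_p(1)$ and $\zeta_p(1)^2/\zeta_p(2)$ for a principal series with exactly one ramified character. In all other cases $\|W^{\rm new}\|=1$, and either $\sigma$ is a twist of one of the above, or $\sigma$ is supercuspidal and $L(1,\sigma\times\tilde\sigma)\in\{\zeta_p(1),\zeta_p(2)\}$.

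Global $L$-functions have no archimedean factor. If a smooth vector $\phi$ in a cusp form $\pi$ has Whittaker function $\prod_vW_v$, then by Rankin--Selberg theory \cite[\S2.2]{MV}
\begin{equation}\label{RSnorm}
\|\phi\|^2=c_1L(1,\Ad\pi)\,\|W_\infty\|^2\prod_p\frac{\|W_p\|^2}{\ell(\pi_p)}
\end{equation}
with an absolute constant $c_1>0$.

\section{The large sieve for coherent families}

In this section we prove a large sieve inequality under an abstract local assumption.

\begin{definition}[Coherent set]
A set $\Omega$ of local representations of $G(\Q_p)$ is \emph{$(k,\eta)$-coherent} if there is a unit vector $\Theta\in L^2(K_0(p^k))$ such that each $\sigma\in\Omega$ has a Whittaker function $W$ with
\[
\int_{K_0(p^k)}W\,\overline\Theta=1\qquad\text{and}\qquad\|W\|^2\le\eta\,\ell(\sigma).
\]
\end{definition}

\begin{theorem}\label{abstract}
Let $\cF$ be a finite set of cusp forms with central character $\omega$. Let $S=S_0\sqcup S_1$ be a finite set of primes outside which $\omega$ is unramified, let $M=\prod_{p\in S}p^{k_p}$, and let $R,Y\ge1$. Suppose that:
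\begin{enumerate}
\item for $p\in S_0$, we have $c(\pi_p)\le k_p$ for all $\pi\in\cF$;
\item for $p\in S_1$, the set $\{\pi_p:\pi\in\cF\}$ is $(k_p,\eta_p)$-coherent;
\item the prime-to-$S$ part of $q(\pi)$ is at most $R$ for all $\pi\in\cF$;
\item there is a cusp form $\pi_0$ with $d_\infty(\pi,\pi_0)\le Y$ for all $\pi\in\cF$.
\end{enumerate}
Put $\eta=\prod_{p\in S_1}\eta_p$. If $a_n$ is supported on integers prime to $S_1$, then
\[
\mathcal S(\cF,\mathbf a)\ll_\eps(RX)^\eps\,\eta\,\frac{\nu(M)}M\,(MYR^2+X)\|\mathbf a\|^2 .
\]
If $R=1$, this holds with $\eps=0$ and an absolute implied constant.
\end{theorem}

\subsection{The archimedean place}

\begin{lemma}\label{arch}
There is an absolute constant $c_2>0$ with the following property. Let $Y\ge1$, let $\mu_0\in[-Y^2,Y^2]$, and put $\delta=c_2/Y$. There is a continuous family of unit vectors $\Theta_\xi\in L^2([1,2],d^\times y)$, for $|\xi|\le\delta$, such that each local representation $\sigma$ of $G(\R)$ with Casimir eigenvalue $\mu\in[\mu_0-Y,\mu_0+Y]$ has a Whittaker function $W$ with
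\[
\frac1{2\delta}\int_{-\delta}^{\delta}\int_1^2W(a(y)\nb(\xi))\overline{\Theta_\xi(y)}\,d^\times y\,d\xi=1\qquad\text{and}\qquad\|W\|\le2 .
\]
\end{lemma}

\begin{proof}
Let $E,H,F$ be the standard basis of $\mathfrak{sl}_2$. In the Kirillov model $E$ acts by $2\pi iy$, the element $H$ acts by $2y\partial_y$, and $\frac14(H^2-2H)+EF$ acts by $-\mu$. Hence the unitary group $x\mapsto\sigma(\nb(2\pi x))$ has generator
\[
\mathcal D_\mu=2\pi F=i(y\partial_y^2+\mu/y).
\]
We construct an approximate orbit of this group that does not depend on $\sigma$. Define, for $|z|<1/4$,
\[
h(z)=\tfrac12(1-\sqrt{1+4z})=\sum_{j\ge1}h_jz^j,\qquad g(z)=\sum_{j\ge1}\frac{h_jz^j}{1-2j},
\]
so that $h^2-h=z$ and $g-2zg'=h$. For $1\le y\le2$ and $|x|\le1/(4Y)$ put
\[
\varphi(x,y)=\frac yx\,g(z),\qquad z=\frac{\mu_0x^2}{y^2}.
\]
Here $|z|\le1/16$, and $\varphi$ is real and smooth, with $\varphi(0,y)=0$. We have $\varphi_y=h(z)/x$ and $\varphi_x=-yh(z)/x^2$. Therefore
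\[
\varphi_x+y\varphi_y^2=\mu_0/y,\qquad|\varphi_y|+|\varphi_{yy}|\ll|\mu_0x|\le Y .
\]
Fix $v\in C_c^\infty((1,2))$ of norm $1$, and let $u_x(y)=e^{i\varphi(x,y)}v(y)$. Then
\[
(\partial_x-\mathcal D_\mu)u_x=e^{i\varphi}\Big(i\frac{\mu_0-\mu}{y}v-iyv''+2y\varphi_yv'+y\varphi_{yy}v\Big),
\]
which has norm $O(Y)$. So the derivative of $x\mapsto\sigma(\nb(-2\pi x))u_x$ has norm $O(Y)$, and
\[
\|\sigma(\nb(2\pi x))v-u_x\|\ll|x|Y .
\]
Put $\Theta_\xi=u_{\xi/2\pi}$. If $c_2$ is small enough, then $\mathrm{Re}\,\langle\sigma(\nb(\xi))v,\Theta_\xi\rangle\ge1/2$ for $|\xi|\le\delta$. A multiple of $v$ is then the required vector.
\end{proof}

\subsection{The projective line}
Young \cite[Thm.\ 1.3]{You} proved that for all complex numbers $\alpha_{a,b}$,
\begin{equation}\label{young}
\sum_{m\le R}\ \sideset{}{^*}\sum_{\chi\bmod m}\Big|\sum_{\substack{(a,b)=1\\0<|ab|\le A}}\alpha_{a,b}\,\chi(a)\overline{\chi(b)}\Big|^2\ll_\eps(R^2+A)^{1+\eps}\sum_{a,b}|\alpha_{a,b}|^2,
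\end{equation}
where $\chi$ runs over primitive characters. We need a version for functions on $\PP^1(\Z/r\Z)$, a set with $\nu(r)$ elements. Let $V_r$ be the space of such functions that sum to zero on every fibre of $\PP^1(\Z/r\Z)\to\PP^1(\Z/\frac rp\Z)$, for every prime $p\mid r$.

\begin{lemma}\label{P1}
Let $F_r\in V_r$ for $r\le R$, and let $A_1,A_2>0$ and $A=A_1A_2$. Then
\[
\sum_{\substack{(a,b)=1\\|a|\le A_1,\ |b|\le A_2}}\Big|\sum_{r\le R}F_r(a:b)\Big|^2\ll_\eps(R^2+A)^{1+\eps}\sum_{r\le R}\|F_r\|^2 .
\]
If $R=1$, this holds with $\eps=0$.
\end{lemma}

\begin{proof}
There are at most $4$ pairs with $ab=0$ and at most $4A$ others, which settles the case $R=1$. In general $|F_r(a:b)|^2\le\nu(r)\|F_r\|^2$, so the pairs with $ab=0$ are acceptable by Cauchy's inequality.

Let $r=e_1e_2m$ with $(e_1,e_2)=1$, and let $\chi$ be primitive modulo $m$. Define a function on $\PP^1(\Z/r\Z)$ by
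\[
B_{e_1,e_2,\chi}(a:b)=\sqrt{e_1e_2}\,\chi(a/e_1)\overline{\chi(b/e_2)}\quad\text{if }e_1\mid a,\ e_2\mid b,
\]
and $0$ otherwise. Up to a constant of modulus $1$, it is the tensor product of the corresponding functions modulo the prime powers $p^j\,\|\,r$. Also $V_r=\bigotimes V_{p^j}$.

Suppose that $r=p^j$. The number of these functions is $\varphi(p^j)+\varphi(p^{j-1})$, where $\varphi$ is now Euler's function, and this equals $\nu(p^j)-\nu(p^{j-1})=\dim V_r$. They are pairwise orthogonal. Those with $m>1$ lie in $V_r$ and have squared norm $(p-1)/(p+1)$. The other two are $B_{p^j,1,1}$ and $B_{1,p^j,1}$. The orthogonal projection of the first to $V_r$ is
\[
B_{p^j,1,1}-\vartheta p^{-1/2}B_{p^{j-1},1,1},\qquad\vartheta=\begin{cases}1&\text{if }j\ge2,\\p/(p+1)&\text{if }j=1,\end{cases}
\]
and similarly for the second. The Gram matrix of these two projections has least eigenvalue $(p-1)/(p+1)$ if $j\ge2$, and $p(p-1)/(p+1)^2$ if $j=1$. So the projections of all the functions form a basis of $V_{p^j}$ whose Gram matrix has eigenvalues at least $2/9$.

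It follows that each $F_r$ is a combination of the projections to $V_r$ of the $B_{e_1,e_2,\chi}$, with coefficients of square sum $\ll r^\eps\|F_r\|^2$. Each projection is a combination of the $B_{e_1/g_1,e_2/g_2,\chi}$ with $g_i\mid e_i$, whose coefficients have modulus at most $(g_1g_2)^{-1/2}$. By Cauchy's inequality in $g_1,g_2$ and the divisor bound, we get on $\PP^1(\Q)$
\[
\sum_{r\le R}F_r=\sum_{e_1e_2m\le R}\ \sideset{}{^*}\sum_{\chi\bmod m}\beta_{e_1,e_2,\chi}B_{e_1,e_2,\chi},\qquad\sum|\beta_{e_1,e_2,\chi}|^2\ll R^\eps\sum_r\|F_r\|^2 .
\]
At a point with $ab\ne0$, only $O(|ab|^\eps)$ pairs $(e_1,e_2)$ contribute. We apply Cauchy's inequality to these pairs and then sum over $(a,b)$. By the dual of \eqref{young}, each $(e_1,e_2)$ contributes
\[
\ll A^\eps e_1e_2\Big(\frac{R^2}{(e_1e_2)^2}+\frac A{e_1e_2}\Big)^{1+\eps}\sum_\chi|\beta_{e_1,e_2,\chi}|^2 ,
\]
and the lemma follows.
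\end{proof}

\subsection{Proof of Theorem \ref{abstract}}
By duality it suffices to bound
\[
\Sigma=\sum_{\substack{n\le X\\(n,S_1)=1}}\Big|\sum_{\pi\in\cF}b_\pi\lambda_\pi(n)\Big|^2\qquad\text{when}\qquad\sum_{\pi\in\cF}|b_\pi|^2L(1,\Ad\pi)=1 .
\]

\subsubsection{Choice of vectors}
For $\pi\in\cF$, let $\phi_\pi\in\pi$ have Whittaker function $\prod_vW_{\pi,v}$, chosen as follows. For $p\notin S_1$ take the newvector with $W_{\pi,p}(1)=1$. For $p\in S_1$ take the vector given by coherence, with corresponding function $\Theta_p$. At $\infty$ take the vector of Lemma \ref{arch} with $\mu_0=\frac14+t_{\pi_0}^2$. The lemma applies because condition (4) gives $|t_\pi^2-t_{\pi_0}^2|\le Y$ and $\frac12+|t_{\pi_0}|\le Y$.

Put $\phi=\sum_\pi b_\pi\phi_\pi$. Write $\phi=\sum_{r\le R}\phi_r$ according to the prime-to-$S$ part $r$ of the conductor. Distinct cusp forms are orthogonal, so \eqref{newnorm} and \eqref{RSnorm} give
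\begin{equation}\label{phinorm}
\sum_r\|\phi_r\|^2\ll\eta .
\end{equation}

Let $\Gamma=\SL_2(\Z)$, $\mathbf K_S=\prod_{p\in S}G(\Z_p)$ and $\mathbf K^S=\prod_{p\notin S}G(\Z_p)$. We regard automorphic forms as functions on
\[
Z(\R)^+G(\Q)\backslash G(\mathbb A)=\Gamma\backslash\big(\SL_2(\R)\times\mathbf K_S\times\mathbf K^S\big).
\]
Let $U=\prod_{p\in S}K_0(p^{k_p})$. We give $U$ the measure induced from $\mathbf K_S$, so that it has volume $1/\nu(M)$. Let $\cR\subset\SL_2(\R)$ be the set of matrices
\[
g=y^{-1/2}n(x)a(y)\nb(\xi),\qquad0\le x<1,\quad y\ge1/X,\quad|\xi|\le\delta .
\]
Haar measure is $dg=y^{-2}dx\,dy\,d\xi$. We estimate in two ways the integral
\[
I=\int_{\cR}\int_U|\phi(g,u,1)|^2\,du\,dg .
\]

\subsubsection{Lower bound}
The inner integral has period $1$ in $x$, because $\phi(n(1)g,u,1)=\phi(g,n(-1)u,1)$. So its integral over $0\le x<1$ is its mean value over $x\in\R$, which we compute by Parseval's identity from the Fourier--Whittaker expansion. We keep only the integer frequencies $1\le n\le X$ that are prime to $S_1$.

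For $p\in S_0$, the group $K_0(p^{k_p})$ acts on all the $W_{\pi,p}$ through the same character. Hence, up to a factor of modulus $1$, the coefficient of $e(nx)$ is
\[
\sum_\pi b_\pi\frac{\lambda_\pi(n)}{\sqrt n}\,W_{\pi,\infty}(a(ny)\nb(\xi))\prod_{p\in S_1}W_{\pi,p}(a(n)u_p).
\]
Substitute $y\mapsto y/n$, and $u_p\mapsto a(n)^{-1}u_p$ for $p\in S_1$. The first substitution turns $n^{-1}y^{-2}dy$ into $y^{-2}dy$, and the new range $y\ge n/X$ contains $[1,2]$. For each $n$ we apply the Cauchy--Schwarz inequality against $\Theta_\xi(y)\prod_{p\in S_1}\Theta_p(u_p)$. All the local pairings equal $1$, so
\begin{equation}\label{lower}
I\gg\frac{\delta}{\nu(M)}\,\Sigma .
\end{equation}

\subsubsection{Upper bound}
Let $\mathcal E$ be a fundamental domain for $\Gamma\backslash\SL_2(\R)$. By automorphy,
\[
I=\int_{\mathcal E}\int_{\mathbf K_S}\ \sum_{\substack{\gamma\in\Gamma\\\gamma g\in\cR,\ \gamma u\in U}}|\phi(g,u,\gamma^{-1})|^2\,du\,dg .
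\]
Fix $g$ and $u$. For $\kappa\in\mathbf K^S$ with bottom row $(c,d)$, put $F_r(c:d)=\phi_r(g,u,\kappa^{-1})$. Outside $S$, the form $\phi_r$ is a sum of newvectors of conductor $r$ with unramified central character. So it is right invariant under $K_0(r)$, and its average over $K_0(r/p)$ vanishes for each $p\mid r$. This says that $F_r$ is a well-defined element of $V_r$. Moreover
\[
\|F_r\|^2=\int_{\mathbf K^S}|\phi_r(g,u,\kappa)|^2\,d\kappa .
\]

Since $0\le x<1$ on $\cR$, each $\gamma$ in the sum is determined by its bottom row $(c,d)$. The condition $\gamma u\in U$ puts $(c,d)$ in a sublattice $\Lambda\subseteq\Z^2$ of index $M$. The bottom row of $\gamma g$ is $y^{-1/2}(\xi,1)$, so
\[
(c,d)g\in[-\delta\sqrt X,\delta\sqrt X]\times[-\sqrt X,\sqrt X].
\]
Thus $(c,d)$ lies in an ellipse centered at the origin of area $O(\delta X)$. Take a basis of $\Lambda$ that is reduced for the quadratic form of this ellipse, and let $h$ be the matrix with these rows. Then $(c,d)=(a,b)h$, where
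\[
(a,b)=1,\qquad|a|\le A_1,\qquad|b|\le A_2,\qquad A_1A_2\ll\delta X/M .
\]
As $\det h=\pm M$ is prime to $r$, the function $(a:b)\mapsto F_r((a,b)h)$ lies in $V_r$ and has the same norm as $F_r$. We apply Lemma \ref{P1}, integrate over $g$ and $u$, and use \eqref{phinorm}. This gives
\[
I\ll\eta\,\Big(R^2+\frac{X}{MY}\Big)^{1+\eps},
\]
with $\eps=0$ if $R=1$. Comparison with \eqref{lower} proves the theorem. \qed

\section{Test vectors for local representations}

\subsection{Conductors of pairs}
We use two results of Bushnell and Henniart \cite[Cor.\ A and \S3.2]{BH}. Let $\sigma_0$ be supercuspidal and twist-minimal. Then for all local representations $\sigma$ and all characters $\chi$,
\begin{equation}\label{BH}
c(\sigma\times\tilde\sigma_0)\ge c(\sigma_0),\qquad c(\sigma_0\otimes\chi)=\max(c(\sigma_0),2c(\chi)).
\end{equation}

\begin{lemma}\label{cond}
Let $\sigma,\sigma_0$ be local representations of $G(\Q_p)$ with the same central character $\omega$.
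\begin{enumerate}
\item If $L(s,\sigma_0)\ne1$, then $c(\sigma\times\tilde\sigma_0)=2\max(c(\sigma),c(\sigma_0))$.
\item In all cases $c(\sigma\times\tilde\sigma_0)$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $\sigma_0$ is induced from $\chi$ and $\omega\chi^{-1}$, with $\chi$ unramified. Then
\[
c(\sigma\times\tilde\sigma_0)=c(\sigma)+c(\sigma\otimes\omega^{-1})=c(\sigma)+c(\tilde\sigma)=2c(\sigma),
\]
and $c(\sigma_0)=c(\omega)\le c(\sigma)$. Otherwise $\sigma_0$ is an unramified twist of Steinberg, and $\omega$ is unramified. If $c(\sigma)\le1$, the exponent is $2$. If $c(\sigma)\ge2$, the Langlands parameter of $\sigma$ has no inertia invariants, and the exponent is $2c(\sigma)$.

(2) The exponent is symmetric in $\sigma,\sigma_0$ and is unchanged when both are twisted by one character. By (1) we may therefore assume that both are supercuspidal, with irreducible parameters $\rho,\rho_0$ of equal determinant. The representation $\rho\otimes\rho_0^\vee$ acts on $2\times2$ matrices by $A\mapsto\rho A\rho_0^{-1}$. It preserves the quadratic form $\det A$ and has trivial determinant. Its image is finite, because $\rho$ and $\rho_0$ are scalar on a subgroup of finite index, which then acts by $\pm1$. So it is conjugate to a Galois representation with values in $\SO_4(\R)$. By a theorem of Serre \cite{Se}, a real representation with trivial determinant has even Artin conductor exponent.
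\end{proof}

\subsection{Proof of Theorem \ref{local}}
We may assume that at least one $\sigma$ as in the statement exists. The statement is unchanged if all representations are twisted by one unitary character $\chi$, since we may multiply $W$ and $\Theta$ by $\chi\circ\det$. Let $\omega$ be the central character.

\subsubsection{Principal series and special representations}
If $\sigma_0$ is not supercuspidal, we twist so that $L(s,\sigma_0)\ne1$. Lemma \ref{cond} gives $c(\sigma)\le k$. Take $W=W^{\rm new}$. Its value at $\left(\begin{smallmatrix}*&*\\ *&d\end{smallmatrix}\right)\in K_0(p^k)$ is $\omega(d)$, or $1$ if $k=0$, and so does not depend on $\sigma$. The bound for the norm is \eqref{newnorm}.

\subsubsection{Supercuspidal representations}
We twist so that $\sigma_0$ is twist-minimal. Put $c_0=c(\sigma_0)$ and $m=\lceil c_0/2\rceil$. By \eqref{BH} we have $k\ge m\ge1$. Since $\sigma_0\otimes\omega^{-1}\simeq\tilde\sigma_0$, it also follows from \eqref{BH} that $c(\omega)\le c_0/2$.

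Let $W\in\sigma$ and $W_0\in\sigma_0$ be the vectors with
\[
W(a(y))=W_0(a(y))=1_{\Z_p^\times}(y).
\]
They have norm $1$, and $\ell(\sigma)\ge1$. We shall show that they agree on $K_0(p^k)$.

\begin{lemma}\label{support}
If $x\in p^m\Z_p$, then $y\mapsto W_0(a(y)\nb(x))$ is supported on $\Z_p^\times$.
\end{lemma}

\begin{proof}
For a character $\chi$ with $\chi(p)=1$, let $1_{\chi,j}$ be the function equal to $\chi$ on $p^j\Z_p^\times$ and to $0$ elsewhere. In the Kirillov model of $\sigma_0$, the element $w$ sends $1_{\chi,j}$ to a multiple of the restriction of $\omega\chi^{-1}$ to $p^{-j-c(\sigma_0\otimes\chi^{-1})}\Z_p^\times$; see \cite[(9)]{Yos}.

Now $\nb(x)=w^{-1}n(-x)w$. The vector $\sigma_0(w)W_0$ is a multiple of $\omega$ on $p^{-c_0}\Z_p^\times$. Applying $n(-x)$ multiplies it by $\psi(-xy)$. The result is a combination of the $1_{\chi,-c_0}$ with $c(\chi)\le\max(c(\omega),c_0-m)\le c_0/2$. For these $\chi$ we have $c(\sigma_0\otimes\chi^{-1})=c_0$ by \eqref{BH}. So $w^{-1}=-w$ carries each of them to a function supported on $\Z_p^\times$.
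\end{proof}

For $j\ge m$ put
\[
U_j=p^j\int_{p^j\Z_p}\big\langle\sigma(\nb(x))W,\ \sigma_0(\nb(x))W_0\big\rangle\,dx ,
\]
where the inner product is taken in $L^2(\Q_p^\times)$. By smoothness, $U_j=1$ for all large $j$.

\begin{lemma}\label{step}
If $j\ge m$ and $U_j\ne U_{j+1}$, then $c(\sigma\times\tilde\sigma_0)=2j+2$.
\end{lemma}

\begin{proof}
For a Schwartz function $\Phi$ on $\Q_p^2$, consider the Rankin--Selberg integral
\[
\Psi(s,\Phi)=\int_{\mathbf N(\Q_p)\backslash G(\Q_p)}W(g)\overline{W_0(g)}\,\Phi((0,1)g)\,|\det g|^s\,dg .
\]
The central characters of $W$ and $\overline{W_0}$ cancel. So the functional equation \cite[Thm.\ 14.8]{Ja} reads
\begin{equation}\label{FE}
\Psi(1-s,\widehat\Phi)=\pm\gamma(s,\sigma\times\tilde\sigma_0,\psi)\Psi(s,\Phi),\qquad\widehat\Phi(x,y)=\iint\Phi(u,v)\psi(yu-xv)\,du\,dv .
\end{equation}
We take
\[
\Phi(u,v)=\big(1_{p^j\Z_p}(u)-p\,1_{p^{j+1}\Z_p}(u)\big)1_{\Z_p^\times}(v).
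\]
Use the coordinates $g=z\,a(y)\nb(x)$, in which $(0,1)g=(zx,z)$ and $dg=|y|^{-1}d^\times z\,d^\times y\,dx$. The integrand is supported on $|z|=1$ and $x\in p^j\Z_p$, and hence, by Lemma \ref{support}, on $|y|=1$. Therefore
\[
\Psi(s,\Phi)=p^{-j}(U_j-U_{j+1})
\]
for all $s$. Next,
\[
\widehat\Phi(x,y)=-p^{-j}1_{p^{-j-1}\Z_p^\times}(y)\big(1_{\Z_p}(x)-p^{-1}1_{p^{-1}\Z_p}(x)\big)=p^{-j-1}\Phi(p^{j+1}x,p^{j+1}y).
\]
Rescaling $g$ gives $\Psi(1-s,\widehat\Phi)=p^{(j+1)(1-2s)}\Psi(1-s,\Phi)$. If $U_j\ne U_{j+1}$, then \eqref{FE} yields
\[
\gamma(s,\sigma\times\tilde\sigma_0,\psi)=\pm p^{(2j+2)(\frac12-s)} .
\]
Since $\sigma_0$ is supercuspidal, any poles of $L(s,\sigma\times\tilde\sigma_0)$ lie on $\mathrm{Re}\,s=0$, and any poles of $L(1-s,\tilde\sigma\times\sigma_0)$ lie on $\mathrm{Re}\,s=1$. They cannot cancel in the $\gamma$-factor, which has no zeros or poles. So both $L$-factors are $1$, the $\gamma$-factor equals the $\eps$-factor, and the conductor exponent is $2j+2$.
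\end{proof}

Since $c(\sigma\times\tilde\sigma_0)\le2k$, Lemma \ref{step} gives $U_j=U_{j+1}$ for all $j\ge k$. Hence $U_k=1$. But $U_k$ is an average of inner products of unit vectors, so these vectors are equal:
\[
W(a(y)\nb(x))=W_0(a(y)\nb(x))\qquad(y\in\Q_p^\times,\ x\in p^k\Z_p).
\]
Every element of $K_0(p^k)$ is uniquely of the form $z\,n(b)a(y)\nb(x)$ with $z,y\in\Z_p^\times$, $b\in\Z_p$ and $x\in p^k\Z_p$, and Haar measure is the product measure in these coordinates. So $W$ agrees on $K_0(p^k)$ with $\Theta:=W_0|_{K_0(p^k)}$. By Lemma \ref{support}, $\Theta$ has mean square $\|W_0\|^2=1$. \qed

\section{Applications}

\subsection{Proof of Theorem \ref{sharp}}
Let $S$ consist of the primes that divide $M$ or some $q(\pi)$, and let $k_p=v_p(M)$. Let $S_0$ be the set of $p\in S$ such that $L(s,\pi_p)\ne1$ for some $\pi\in\cF$, and put $S_1=S\setminus S_0$.

For $p\in S_0$, Lemma \ref{cond}(1) shows that $c(\pi_p)\le k_p$ for all $\pi\in\cF$. For $p\in S_1$, the set of the $\pi_p$ is $(k_p,1)$-coherent by Theorem \ref{local}, with $\sigma_0$ any one of them. If $n$ is divisible by a prime of $S_1$, then $\lambda_\pi(n)=0$ for all $\pi\in\cF$, so we may assume that $a_n=0$. Now apply Theorem \ref{abstract} with $R=1$. \qed

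\subsection{Proof of Theorem \ref{main}}
Write $D=D(\cF)$. We have $D\ll Q^{O(1)}$, since $q(\pi\times\tilde\pi')\le q(\pi)^2q(\pi')^2$ by \cite[Cor.\ C]{BH}. We shall divide $\cF$ into $O(Q^\eps)$ classes, to each of which Theorem \ref{abstract} applies with $MYR^2\le2D$.

For positive integers $q,q'$, let $r(q,q')$ be the largest divisor of $q$ prime to $q'$. In any finite set of integers, at least half of the ordered pairs satisfy $r(q,q')\le r(q',q)$. So the set contains a $q_0$ with $r(q,q_0)\le r(q_0,q)$ for at least half of its elements $q$. Apply this to the set of conductors of members of $\cF$, remove these elements $q$, and repeat. This divides $\cF$ into $O(\log2Q)$ subsets $\cF'$, for each of which there is a $\pi_0\in\cF$, of conductor $q_0$ say, with
\begin{equation}\label{private}
r(q(\pi),q_0)\le r(q_0,q(\pi))\qquad(\pi\in\cF').
\end{equation}

For $\pi\in\cF'$, let $S$ be the set of primes dividing both $q(\pi)$ and $q_0$. It contains every prime at which the central character ramifies. By Lemma \ref{cond},
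\[
q(\pi\times\tilde\pi_0)^{1/2}=M\,r(q(\pi),q_0)\,r(q_0,q(\pi)),
\]
where $M$ is an integer composed of primes in $S$. Let $Y$ be the least power of $2$ with $Y\ge d_\infty(\pi,\pi_0)$. By \eqref{private},
\[
MY\,r(q(\pi),q_0)^2\le2D .
\]
We group the members of $\cF'$ according to the triple $(S,M,Y)$. Since $M\mid q_0^\infty$ and $M,Y\le2D$, there are $O(Q^\eps)$ classes.

Fix a class, and let $R$ be the largest value of $r(q(\pi),q_0)$ on it. Then $MYR^2\le2D$. For $p\in S$, the set of the $\pi_p$ is $(v_p(M),1)$-coherent by Theorem \ref{local} with $\sigma_0=\pi_{0,p}$. We apply Theorem \ref{abstract} with $S_1=S$, and use $L(1,\Ad\pi)\ll Q^\eps$ \cite{LiX}. This proves \eqref{eq:main} for the class when $a_n$ is supported on integers prime to $S$.

In general write $n=n_1n_2$, where $n_1$ is composed of primes in $S$ and $n_2$ is prime to $S$. Each $\pi$ in the class is ramified at every prime of $S$, so $|\lambda_\pi(n_1)|\le1$. There are $O((QX)^\eps)$ values of $n_1$, and Cauchy's inequality in $n_1$ completes the proof. \qed

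\subsection{Proof of Theorem \ref{noFTB}}
We claim that for each $p\mid N$, the local representations $\sigma$ with $\sigma(f_p)\ne0$ form a union of two $(k_p,\eta_p)$-coherent sets, where $\eta_p=8f_p(1)/\nu(p^{k_p})$. Granting this, we split $\cF$ into $2^{\#\{p\mid N\}}$ parts. Theorem \ref{abstract}, with $S_1=\{p\mid N\}$, $M=k(f)$ and $R=1$, then gives the result.

Write $k=k_p$. If $f_p=\nu(p^c)1_{ZK_0(p^c)}$, then $k=c$, and the claim holds with newvectors and $\Theta=1$. So let $f_p$ be a newform projector supported on $ZK'$, where $K'=a(y)^{-1}G(\Z_p)a(y)$. By \cite[\S\S1.3, 3.2, 4.2, 4.3]{HPY}, the function $f_p$ is a self-adjoint idempotent, $k\ge\max(0,v_p(y))$, and
\[
\delta_p:=\int_{\Q_p}f_p(n(x))\psi(x)\,dx\quad\text{satisfies}\quad0<\delta_p\le2f_p(1).
\]

The local Kloosterman sums of modulus $p^j$ are the values of the Fourier transform of $(x_1,x_2)\mapsto f_p(n(x_1)a(p^{-2j})w\,n(x_2))$. They vanish for $j<k$. By Fourier inversion and the invariance under $a(\Z_p^\times)$, every $g\in K'$ with $f_p(g)\ne0$ has a bottom row $(c,d)$ with $v_p(c)\ge k$. If $d$ is a unit, then $g$ lies in $E_1:=Z\mathbf NK_0(p^k)$. If not, then $v_p(c)=v_p(y)=k$, and $g\,n(-p^{-k})\in E_1$. Put $g_1=1$, $g_2=n(p^{-k})$ and $E_2=E_1g_2\setminus E_1$. Then the function
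\[
\Phi(g)=\int_{\Q_p}\overline{f_p(n(x)g)\psi(x)}\,dx
\]
is supported on $E_1\sqcup E_2$.

Suppose that $\sigma(f_p)\ne0$, and let $W=W^{\rm new}$. Unfolding, and using $f_p*f_p^*=f_p$ and $\sigma(f_p)W=W$, we find
\[
\int_{Z\mathbf N\backslash G}|\Phi|^2=\delta_p,\qquad\int_{Z\mathbf N\backslash G}W\,\overline\Phi=W(1)=1 .
\]
For $i=1$ or $i=2$, the set $E_i$ contributes at least $1/2$ in absolute value to the second integral. Define $\Theta_i(u)=(1_{E_i}\Phi)(ug_i)$ for $u\in K_0(p^k)$. Since $Z\mathbf N\backslash E_1$ has volume $1/\nu(p^k)$,
\[
\|\Theta_i\|^2\le\nu(p^k)\delta_p,\qquad\Big|\int_{K_0(p^k)}W(ug_i)\overline{\Theta_i(u)}\,du\Big|\ge\frac{\nu(p^k)}2 .
\]
We normalize $\Theta_i$, rescale $\sigma(g_i)W$, and use \eqref{newnorm}. This shows that the $\sigma$ with a given value of $i$ form a $(k,4\delta_p/\nu(p^k))$-coherent set, which proves the claim. \qed

\section{A family with no optimal large sieve}

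In this section we prove Theorem \ref{counter}. Let $p>3$.

\subsection{The family}
Let $\chi$ be a primitive Dirichlet character modulo $p^3$. Define $\ell_\chi\in(\Z/p^2\Z)^\times$ by
\[
\chi(\exp(pv))=e(\ell_\chi v/p^2),
\]
where $\exp$ is the $p$-adic exponential. Let $\cF_\chi$ consist of the twists by $\overline\chi$ of the newforms in $S_{12}(p^3,\chi^2)$. These are exactly the newforms of weight $12$, level $p^6$ and trivial character whose component at $p$ is a principal series induced from characters equal to $\chi^{\pm1}$ on $\Z_p^\times$. We have $\cF_\chi=\cF_{\overline\chi}$, and otherwise these sets are disjoint.

Since $\chi^2$ is primitive, the space $S_{12}(p^3,\chi^2)$ has no oldforms, and $|\cF_\chi|\asymp p^3$. We apply the classical Petersson formula \cite[Prop.\ 14.5]{IK} to this space, with the trivial bound for Kloosterman sums and $J_{11}(x)\ll x^{11}$. It gives
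\begin{equation}\label{pet}
\sum_{\pi\in\cF_\chi}\frac{|\lambda_\pi(m)|^2}{L(1,\Ad\pi)}\asymp p^3\qquad(m<2p,\ p\nmid m).
\end{equation}

Let $\mathcal X$ be the set of $\chi$ such that
\[
\ell_\chi^2\equiv m_\chi\pmod{p^2}\quad\text{for some integer }m_\chi\text{ with }p<m_\chi<2p .
\]
There are $(p-1)/2$ possible values of $m_\chi$. Each gives two values of $\ell_\chi$, and each of those gives $p-1$ characters. So $|\mathcal X|=(p-1)^2$, and $\cF=\bigcup_{\chi\in\mathcal X}\cF_\chi$ has $|\cF|\asymp p^5$.

Let $f_p$ be the sum, over $\chi\in\mathcal X$ up to conjugation, of the newform projectors $f_\chi$ of \cite[\S7.2]{HPY}. Let $f$ be unramified at the other primes. The $f_\chi$ are supported on disjoint sets of representations, and they satisfy the geometric assumptions with the same $y=p^3$. Hence $f$ satisfies TF. It satisfies FTB by the triangle inequality, since each $f_\chi$ does. It satisfies NmL because in weight $12$ it cuts out exactly $\cF$.

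\subsection{Root numbers}

\begin{lemma}\label{root}
Let $\pi\in\cF_\chi$, and let $\theta$ be any Dirichlet character modulo $p^2$. Then $L(s,\pi\otimes\theta)=\sum_n\lambda_\pi(n)\theta(n)n^{-s}$ has conductor $p^6$ and root number $\chi(-1)\theta(-\ell_\chi^2)$.
\end{lemma}

\begin{proof}
Both $\chi\theta$ and $\overline\chi\theta$ are primitive modulo $p^3$. So the Euler factor at $p$ is trivial, the conductor is $p^6$, and the root number is $i^{12}\tau(\chi\theta)\tau(\overline\chi\theta)/p^3$. The unramified parts of the two inducing characters cancel here, because the two conductors are equal. Write the product of Gauss sums as a sum over units $x,y$ and substitute $x=-yz$. This gives
\[
\tau(\chi\theta)\tau(\overline\chi\theta)=\chi(-1)\sideset{}{^*}\sum_{y,z\bmod p^3}\chi(z)\theta(-y^2z)\,e\Big(\frac{y(1-z)}{p^3}\Big).
\]
Shifting $y$ by multiples of $p^2$ shows that only $z\equiv1\pmod p$ contribute. Write $z=\exp(pv)$ with $v$ modulo $p^2$, and replace $y$ by $y\exp(-pv/2)$. Since $p>3$,
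\[
\exp(pv/2)-\exp(-pv/2)\equiv pv\pmod{p^3}.
\]
The product is therefore
\[
\chi(-1)\sideset{}{^*}\sum_{y\bmod p^3}\theta(-y^2)\sum_{v\bmod p^2}e\Big(\frac{(\ell_\chi-y)v}{p^2}\Big)=p^3\chi(-1)\theta(-\ell_\chi^2).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{counter}}
Let $V(x)=x^6e^{-2\pi x}$, whose Mellin transform is $(2\pi)^{-s-6}\Gamma(s+6)$. By Lemma \ref{root}, the functional equation of $L(s,\pi\otimes\theta)$ gives
\[
\sum_n\frac{\lambda_\pi(n)\theta(n)}{\sqrt n}V\Big(\frac n{p^5}\Big)=\chi(-1)\theta(-\ell_\chi^2)\sum_m\frac{\lambda_\pi(m)\overline{\theta(m)}}{\sqrt m}V\Big(\frac mp\Big).
\]
We multiply by $\theta(-1)$ and average over $\theta$ modulo $p^2$, to obtain
\begin{equation}\label{voronoi}
\sum_{n\equiv-1\,(p^2)}\frac{\lambda_\pi(n)}{\sqrt n}V\Big(\frac n{p^5}\Big)=\chi(-1)\sum_{m\equiv\ell_\chi^2\,(p^2)}\frac{\lambda_\pi(m)}{\sqrt m}V\Big(\frac mp\Big).
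\end{equation}
Let $a_n=n^{-1/2}V(n/p^5)$ if $n\equiv-1\pmod{p^2}$ and $n\le X=2p^5\log p$, and let $a_n=0$ otherwise. Then $\|\mathbf a\|^2\asymp p^{-2}$.

Suppose that $\chi\in\mathcal X$. Since $|\lambda_\pi(n)|\le2\sqrt n$, the terms of \eqref{voronoi} with $n>X$ or $m>p^2$ contribute $O(p^{-7})$. Only $m=m_\chi$ remains on the right, so
\[
\sum_{n\le X}a_n\lambda_\pi(n)=\chi(-1)\frac{\lambda_\pi(m_\chi)}{\sqrt{m_\chi}}V\Big(\frac{m_\chi}p\Big)+O(p^{-7})\qquad(\pi\in\cF_\chi).
\]
Here $V(m_\chi/p)\asymp1$. By \eqref{pet},
\[
\mathcal S(\cF,\mathbf a)\gg|\mathcal X|\,p^3\,p^{-1}\asymp p^6\|\mathbf a\|^2 .
\]
For the upper bound, note that the parameter of $\pi_p\times\tilde\pi'_p$ is a sum of four characters of conductor dividing $p^3$. So Theorem \ref{sharp} applies with $M=p^6$ and $Y\asymp1$, and gives $\mathcal S(\cF,\mathbf a)\ll p^6\|\mathbf a\|^2$ for every $\mathbf a$. \qed

\end{document}
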